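\documentclass[10pt]{article}
\usepackage[a4paper, total={6.6in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\Ms}{\mathcal{M}}
\newcommand{\Cat}{\mathcal{C}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\Lip}{\mathsf{Lip}}
\newcommand{\Capa}{\mathsf{Cap}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\supp}{\mathsf{supp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf{e}}

\title{A characterization of the Half Space Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

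\begin{document}
\maketitle

\begin{abstract}
We determine the complete Riemannian manifolds $\M$ that have the Half Space Property of Rosenberg, Schulze and Spruck, that is, for which the slices are the only connected, properly immersed minimal hypersurfaces in a half space of $\M\times\R$. If the Ricci curvature is bounded from below, the property holds if and only if $\M$ is parabolic. With no assumption on the geometry, it holds if and only if a capacity built from the area functional vanishes.

These conditions were known to be sufficient. We prove that they are necessary, in every dimension, by gluing an infinite tree of small catenoids over an arbitrarily small ball of $\M$.
\end{abstract}

\tableofcontents

\section{Introduction}

By the Half Space Theorem of Hoffman and Meeks \cite{HM}, a connected, properly immersed minimal surface of $\R^3$ lying on one side of a plane is itself a plane. Rosenberg, Schulze and Spruck \cite{RSS} turned this statement into a property of the base of a product.

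\begin{definition*}
A complete Riemannian manifold $\M$ has the \emph{Half Space Property} if every connected, properly immersed minimal hypersurface of $\M\times\R$ contained in $\M\times(0,+\infty)$ is a slice $\M\times\{c\}$.
\end{definition*}

The basic problem is to decide which manifolds have this property. Recall that $\M$ is \emph{parabolic} if it has no positive Green's function or, equivalently, if its compact sets have zero capacity. Parabolicity was shown to be sufficient in \cite{RSS} when the sectional curvature is bounded, by Colombo, Magliaro, Mari and Rigoli \cite{CMMR} when the Ricci curvature is bounded from below, and by Ding \cite{Ding} in general. Cucinotta and Mondino \cite{CM} proved versions of this implication in $\mathsf{RCD}(K,N)$ spaces and in weighted manifolds with boundary.

In the opposite direction, to our knowledge, the property was known to fail only in special geometries. Examples are $\R^n$ with $n\ge3$, because of the catenoid, and $\mathbb{H}^2$, which carries non-constant bounded entire minimal graphs \cite{NR}. Entire graphs cannot give a general answer, since the positive ones are constant when the Ricci curvature is non-negative \cite{CMMR}. We show that parabolicity is in fact necessary.

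\begin{thm}\label{T1}
Let $\M$ be a complete Riemannian manifold with Ricci curvature bounded from below. Then $\M$ has the Half Space Property if and only if it is parabolic.
\end{thm}

Without a curvature bound there are non-parabolic manifolds with the Half Space Property (see \cite{Ding} and Example \ref{Ex}), and the Dirichlet energy has to be replaced by the area. Set $\Phi(s):=\sqrt{1+s^2}-1$ and, for $K\subset\M$ compact,
\[
\Capa_\Phi(K):=\inf\Big\{\int_\M\Phi(|\nabla\psi|)\,:\ \psi\in\Lip_c(\M),\ \psi=1\text{ on }K\Big\}.
\]
We call $\M$ \emph{area-parabolic} if $\Capa_\Phi(K)=0$ for every compact $K$. This notion is due to Ding \cite{Ding}, who calls it M-parabolicity and proves that it implies the Half Space Property.

\begin{thm}\label{T2}
Let $\M$ be a complete Riemannian manifold. Then $\M$ has the Half Space Property if and only if it is area-parabolic.
\end{thm}

The new implication in both theorems comes from the following existence result.

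\begin{thm}\label{T3}
Let $\M$ be a complete Riemannian manifold of dimension $n\geq2$ which is not area-parabolic, and let $U\subset\M$ be open and non-empty. Then there is a connected, properly immersed minimal hypersurface $\Sigma$ of $\M\times\R$, contained in $\M\times(0,+\infty)$, on which the height is unbounded. Outside $U\times\R$, it is a locally finite union of graphs of bounded functions on $\M\setminus U$.
\end{thm}

The characterization has consequences that are not visible from the definition.

\begin{corollary}\label{C1}
Let $\M$ be a complete Riemannian manifold.
\begin{enumerate}
\item If a complete manifold $\M'$ is bi-Lipschitz equivalent to $\M$ outside compact sets, then $\M'$ has the Half Space Property if and only if $\M$ does.
\item If $\mathsf{Ric}\ge0$, then $\M$ has the Half Space Property if and only if $\int_1^{+\infty}r\,\vol(B_r(p))^{-1}dr=+\infty$ for some $p\in\M$.
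\item If $\M$ is a regular covering of a closed manifold, then it has the Half Space Property if and only if the deck group has a subgroup of finite index isomorphic to $\{0\}$, $\mathbb{Z}$ or $\mathbb{Z}^2$.
\end{enumerate}
\end{corollary}

\begin{remark*}
The hypersurfaces of Theorem \ref{T3} are immersed, as in the definition of \cite{RSS}. We do not prove that embedded ones exist. In particular we do not obtain a converse to the results of \cite{CM}, which concern sets that are locally boundaries of perimeter minimizers.
\end{remark*}

We now describe the proof of Theorem \ref{T3}. The natural attempt is a catenoid, made of two graphs over $\M$ joined by a small neck. Suitable bounded graphs exist because $\M$ is not area-parabolic. However, the geometry of $\M$ exerts a horizontal force on the neck, and nothing guarantees that this force vanishes at some point. Finitely many further necks nearby do not remove the difficulty, because their mutual forces cancel in pairs.

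We use infinitely many catenoids, indexed by the vertices of a tree. The upper end of each catenoid is joined to the lower ends of its children by much smaller necks, which act as struts. A strut pushes or pulls according to the side on which it is attached. Since both signs are available, the whole structure can be kept over a small ball. The unknown force acting on a catenoid is handed to its children by changing the sizes of the struts. What a catenoid receives from its parent is shared among three children, so the errors do not accumulate. Finally, each generation sits higher than the previous one, which makes the hypersurface proper and keeps it in a half space.

Several ingredients come from earlier work. The analysis of a single neck follows Mazzeo and Pacard \cite{MP} and Fakhi and Pacard \cite{FP}. The balancing of necks as point charges is in the spirit of Traizet \cite{Tr1}, who also constructed a minimal surface by adding infinitely many ends \cite{Tr2}. Sending a bounded error to infinity along a tree is a familiar use of non-amenability, see \cite{BW}.

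Section \ref{S2} collects preliminaries. The two building blocks, graphs and necks, are constructed in Sections \ref{S3} and \ref{S4}. They are assembled in Section \ref{S5}, where Theorem \ref{T3} is proved. Section \ref{S6} contains the proofs of Theorems \ref{T1} and \ref{T2}, and Section \ref{S7} the applications.

\section{Preliminaries}\label{S2}

Manifolds are smooth, connected and without boundary. We assume $n:=\dim\M\ge2$, the case $n=1$ being trivial. H\"older norms have exponent $\alpha:=1/2$.

\subsection{The minimal surface operator}

For a function $u$ we write $W:=\sqrt{1+|\nabla u|^2}$ and $\Ms u:=\operatorname{div}(\nabla u/W)$. We will use that
\begin{equation}\label{EW}
W\le 1+\frac{|\nabla u|^2}{W},\qquad \Phi(|\nabla u|)\le\frac{|\nabla u|^2}{W},\qquad \Phi(s)\le\min\Big\{s,\frac{s^2}{2}\Big\},\qquad \Phi(\lambda s)\le\lambda^2\Phi(s)\ \text{ for }\lambda\ge1 .
\end{equation}
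The following interior gradient estimate is classical, see \cite{Kor} and, on manifolds, \cite{Spr,Eich}.

\begin{proposition}\label{Pgrad}
Let $u\in C^3$ be a bounded solution of $\Ms u=H(x,u)$ on a relatively compact open set $U$, with $H\in C^1$ and $\partial_uH\ge0$. On every $U'\subset\subset U$, $|\nabla u|$ is bounded in terms of $\sup|u|$, the $C^1$ norm of $H$, the sets $U',U$ and smooth bounds for the metric on $U$.
\end{proposition}

Once the gradient is bounded the equation is uniformly elliptic, and higher interior estimates follow from \cite{GT}. To avoid boundary conditions we solve equations on closed manifolds. Every smooth domain $\Omega\subset\subset\M$ has a neighbourhood that embeds isometrically in a closed $n$-manifold, obtained by doubling a larger domain.

\begin{lemma}[Continuity method]\label{Lcont}
Let $\M'$ be closed, let $V\ge0$ be smooth and not identically zero, and let $f\in C^2(\M')$. Suppose that no solution of $\Ms u=Vu+sf$ with $s\in[0,1]$ has $\max|u|=6$. Then $\Ms u=Vu+f$ has a solution with $\max|u|<6$.
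\end{lemma}
\begin{proof}
Consider the set of $s\in[0,1]$ for which there is a solution with $\max|u|<6$. It contains $0$. It is open, because the linearized operator is invertible by the maximum principle. It is closed by Proposition \ref{Pgrad} and the assumption.
\end{proof}

\begin{lemma}[Absorbing collars]\label{Lcollar}
Let $\Omega\subset\subset\M$ be a smooth domain, let $Z\subset\subset\M$ be an open neighbourhood of $\partial\Omega$ and let $\kappa\in(0,1]$. There is $V_0>0$ such that, if $u\in C^2(\bar Z)$ solves $\Ms u=Vu$ in $Z$ with $V\ge V_0$ and $|u|\le6$, then $|u|\le\kappa$ on $\partial\Omega$.
\end{lemma}
\begin{proof}
Take a smooth $b\ge\kappa$ with $b=\kappa$ on $\partial\Omega$ and $b>6$ on $\partial Z$. If $u-b$ has a positive maximum, it is attained in $Z$, and there $V_0\kappa\le Vu=\Ms u\le\Ms b$. This is impossible for $V_0$ large. The same applies to $-u$.
\end{proof}

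\begin{lemma}[No spikes]\label{Lspike}
Let $U'\subset\subset U\subset\subset\M$ be connected open sets. There is $\delta>0$ with the following property. If $u\in C^2(U)$ satisfies $|\Ms u|\le1$ on $\{1<u<3\}$ and
\[
\vol(\{u>1\})+\int_{\{1<u<3\}}\frac{|\nabla u|^2}{W}\le\delta,
\]
then $u<2$ on $U'$. The same $\delta$ works for all metrics close to the given one.
\end{lemma}
\begin{proof}
By \eqref{EW}, the part of the graph in $U\times(1,3)$ has area at most $\delta$. If $u=2$ at a point of $U'$, the monotonicity formula \cite{Sim} bounds this area from below by a positive constant. So for $\delta$ small $u$ omits the value $2$ on $U'$, and $U'\not\subset\{u>1\}$. We conclude since $U'$ is connected.
\end{proof}

\subsection{Area-parabolic manifolds}

\begin{lemma}\label{Lcap}
Suppose that $\M$ is not area-parabolic. For every ball $B$ and every $\delta>0$ there is $\delta'>0$ such that, if $\psi\in\Lip_c(\M)$, $0\le\psi\le1$ and $\int\Phi(|\nabla\psi|)\le\delta'$, then $\vol(B\cap\{\psi=1\})\le\delta$.
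\end{lemma}
\begin{proof}
Otherwise there are $\psi_k$ as in the statement with $\int\Phi(|\nabla\psi_k|)\to0$ and $\vol(B\cap\{\psi_k=1\})>\delta$. Then $\nabla\psi_k\to0$ in $L^1_{loc}$, and so $\psi_k\to1$ in $L^1_{loc}$ by the Poincar\'e inequality. Let $K$ be compact and let $\chi\in\Lip_c(\M)$ be equal to $1$ on $K$. Using $\Phi(s)\le s$ on $\supp\,\chi$, the competitors $\psi_k+\chi(1-\psi_k)$ give $\Capa_\Phi(K)=0$, a contradiction.
\end{proof}

The next result is contained in \cite{Ding}. We give a short proof.

\begin{proposition}\label{PRic}
A parabolic manifold is area-parabolic. The converse holds if the Ricci curvature is bounded from below.
\end{proposition}
\begin{proof}
The first claim follows from $\Phi(s)\le s^2/2$. For the second, let $\{x_i\}$ be a maximal $1$-separated set, and let $\{\chi_i\}$ be a uniformly Lipschitz partition of unity subordinate to the balls $B_2(x_i)$. Let $\psi\in\Lip_c(\M)$ take values in $[0,1]$ and be equal to $1$ on the $4$-neighbourhood of a compact set $K$. Set $\psi^*:=\sum a_i\chi_i$, where $a_i$ is the mean of $\psi$ on $B_2(x_i)$. Then $\psi^*\in\Lip_c(\M)$ and $\psi^*=1$ on $K$.

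Let $m_i$ be the mean of $|\nabla\psi|$ on $B_5(x_i)$. Local doubling and the Poincar\'e inequality \cite{Bus} give $|\nabla\psi^*|\le C\min\{1,m_i\}$ on $B_1(x_i)$. Now $\min\{1,m_i\}^2\le C\Phi(m_i)$, and by Jensen's inequality $\Phi(m_i)$ is at most the mean of $\Phi(|\nabla\psi|)$ on $B_5(x_i)$. These balls have bounded overlap, so $\int|\nabla\psi^*|^2\le C\int\Phi(|\nabla\psi|)$. Hence $K$ has zero capacity if $\M$ is area-parabolic.
\end{proof}

\section{Minimal graphs with small sources}\label{S3}

In this section $(\M,g)$ is complete and not area-parabolic, hence non-compact. Fix $p\in\M$ and a geodesic ball $B$ centered at $p$, of radius less than the injectivity radius at $p$. For $\tau\in(0,1)$ let $g_\tau:=\tau^{-2}g$, and use on $B$ the coordinates $x=\tau^{-1}\exp_p^{-1}$. Here and in Sections \ref{S4} and \ref{S5}, $B_r(x)$ denotes a Euclidean ball in these coordinates, and $B_r:=B_r(0)$.

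As $\tau\to0$, $g_\tau$ converges to the Euclidean metric in $C^\infty_{loc}(\R^n)$. Let $\Ms_\tau$ be the minimal surface operator of $g_\tau$. Then $\Ms_\tau u=f$ if and only if $\Ms(\tau u)=f/\tau$.

Fix $\Lambda,C_0\ge1$ and let $\mathcal F$ be the set of $F\in C^2(\R^n)$ with $\supp\,F\subset\bar B_\Lambda$ and $\|F\|_{C^2}\le C_0$. We denote by $PF$ the Newtonian potential of $F$, so that $\Delta PF=F$ and $\nabla PF\to0$ at infinity. The next proposition is the only point of the construction where the global geometry of $\M$ enters.

\begin{proposition}[Sheets]\label{Psheet}
For every $\eta>0$ there are $\sigma_0,\tau_0>0$ such that, for $0<\sigma\le\sigma_0$ and $0<\tau\le\tau_0$, there is a map $\mathcal F\ni F\mapsto u_F\in C^2(\M)$ with the following properties.
\begin{enumerate}
\item $\Ms_\tau u_F=\sigma F$ on $\M$, $u_F(p)=0$ and $|u_F|\le10/\tau$.
\item $\|\sigma^{-1}\nabla u_F-\nabla PF\|_{C^{1,\alpha}(B_\Lambda)}\le\eta$.
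\item The map is continuous from the $C^0$ topology to $C^2(\bar B_\Lambda)$.
\end{enumerate}
\end{proposition}

We first show that item 2 follows from an energy inequality on $B$.

\begin{lemma}\label{Llocal}
For every $\eta>0$ there are $\sigma_0,\tau_0>0$ such that the following holds for $\sigma\le\sigma_0$, $\tau\le\tau_0$ and $F\in\mathcal F$. Let $u$ solve $\Ms_\tau u=\sigma F$ on $B$ and satisfy, in the metric $g_\tau$,
\begin{equation}\label{EE}
\int_{B\cap\{a<u<b\}}\frac{|\nabla u|^2}{W}\le\sigma\|F\|_{L^1}(b-a)\qquad\text{for all }a<b .
\end{equation}
Then $\osc_{B_\Lambda}u\le4$ and $\|\sigma^{-1}\nabla u-\nabla PF\|_{C^{1,\alpha}(B_\Lambda)}\le\eta$.
\end{lemma}
\begin{proof}
It is enough to prove the conclusions, eventually, along a subsequence of any sequence $(\sigma,\tau,F,u)$ with $\sigma,\tau\to0$. We omit the index, and we may assume that $F\to F_\infty$ in $C^1$. Fix $r\ge\Lambda$. In Steps 1 and 2 the constants may depend on $r$.

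\textbf{Step 1}: eventually $\osc_{B_{4r}}u\le4$.

Let $a$ be a median of $u$ on $B_{8r}$. By the Cauchy--Schwarz inequality, \eqref{EW} and \eqref{EE}, the function $\min\{(u-a)_+,1\}$ has gradient of size $O(\sqrt\sigma)$ in $L^1(B_{8r})$. It vanishes on half of $B_{8r}$, so the Poincar\'e inequality gives $\vol(B_{8r}\cap\{u>a+1\})\to0$. By \eqref{EE} and Lemma \ref{Lspike}, eventually $u-a<2$ on $B_{4r}$. In the same way $a-u<2$.

\textbf{Step 2}: eventually $|\nabla u|\le C\sigma$ on $B_r$.

By Step 1 and Proposition \ref{Pgrad}, $\nabla u$ is bounded in $C^{0,\alpha}(B_{3r})$. So $u$ solves there the linear equation $\operatorname{div}(W^{-1}\nabla u)=\sigma F$, which is uniformly elliptic with H\"older coefficients. For $B_d(y)\subset B_{2r}$, the interior estimate for this equation and \eqref{EE} give
\[
|\nabla u(y)|^2\le Cd^{-n}\int_{B_d(y)}|\nabla u|^2+C\sigma^2\le C\sigma d^{-n}\osc_{B_d(y)}u+C\sigma^2 .
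\]
Let $d(y):=\frac12\operatorname{dist}(y,\partial B_{2r})$, and let $y$ be a point where $d^{n-1}|\nabla u|$ attains its maximum $m$ on $\bar B_{2r}$. On $B_{d(y)}(y)$ we have $|\nabla u|\le Cm\,d(y)^{1-n}$, so the oscillation of $u$ there is at most $Cm\,d(y)^{2-n}$. Hence $m^2\le C\sigma m+C\sigma^2$, that is, $m\le C\sigma$.

\textbf{Step 3}: conclusion.

By Step 2 and Schauder estimates, a subsequence of $\sigma^{-1}(u-u(0))$ converges in $C^{2,\alpha}_{loc}(\R^n)$ to a solution $v$ of $\Delta v=F_\infty$. By \eqref{EE}, $\int_D|\nabla v|^2\le\|F_\infty\|_{L^1}\osc_Dv$ for every ball $D$. For $|x|>2\Lambda$, repeat the argument of Step 2 on $B_{|x|/2}(x)$, where $v$ is harmonic. This gives $|\nabla v(x)|\le C|x|^{1-n}$ with $C$ independent of $x$. So the harmonic field $\nabla v-\nabla PF_\infty$ tends to zero at infinity, and it vanishes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Psheet}]
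Let $B\subset\subset\Omega_0\subset\subset\Omega_1\subset\subset\dots$ be an exhaustion of $\M$ by smooth domains. For $k\ge1$ let $\M_k$ be a closed manifold containing a neighbourhood of $\bar\Omega_k$. Let $V_k\ge0$ be a smooth function on $\M_k$ which vanishes on $\Omega_{k-1}$ and which, near $\partial\Omega_k$, is large enough for Lemma \ref{Lcollar} with $\kappa=1/2$. In the unscaled metric we consider
\begin{equation}\label{Eabs}
\Ms\tilde u=V_k\tilde u+f\quad\text{on }\M_k,\qquad f:=\sigma F/\tau,\quad F\in\mathcal F .
\end{equation}
Note that $\|f\|_{L^1}\le C\sigma\tau^{n-1}$.

\textbf{Step 1}: if $\sigma,\tau$ are small, independently of $k$ and $F$, every solution with $|\tilde u|\le6$ satisfies $|\tilde u|\le5$.

Let $T$ be the truncation to $[a,b]$, and test \eqref{Eabs} with $T(\tilde u)-T(0)$. Since $\tilde u\,(T(\tilde u)-T(0))\ge0$, we obtain
\begin{equation}\label{EE2}
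\int_{\{a<\tilde u<b\}}\frac{|\nabla\tilde u|^2}{W}\le\|f\|_{L^1}(b-a).
\end{equation}
After scaling this gives \eqref{EE} for $u=\tilde u/\tau$, so Lemma \ref{Llocal} applies to $u$.

Suppose that $\max\tilde u>5$. By the maximum principle the maximum is attained in $\bar B_\Lambda$. The oscillation of $\tilde u$ there is at most $4\tau\le1$, so $\tilde u>4$ on $\bar B_\Lambda$. In particular $\Ms\tilde u=0$ on $B\cap\{1<\tilde u<3\}$.

By Lemma \ref{Lcollar}, $\tilde u\le1/2$ on $\partial\Omega_k$. So the function $\psi:=\min\{(2\tilde u-1)_+,1\}$ on $\Omega_k$, extended by zero, belongs to $\Lip_c(\M)$. By \eqref{EW} and \eqref{EE2}, $\int\Phi(|\nabla\psi|)\le2\|f\|_{L^1}$. By Lemma \ref{Lcap}, $\vol(B\cap\{\tilde u\ge1\})$ is as small as we wish. Now \eqref{EE2} and Lemma \ref{Lspike}, applied on $B$, give $\tilde u(p)<2$, a contradiction. The same argument applies to $-\tilde u$.

\textbf{Step 2}: the limit $k\to\infty$.

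The set $\mathcal F$ is convex and contains $0$. By Step 1 and Lemma \ref{Lcont}, equation \eqref{Eabs} has a solution $\tilde u^k_F$ with $|\tilde u^k_F|\le5$. By Proposition \ref{Pgrad}, on each compact set these solutions are bounded in $C^{2,\alpha}$, uniformly in $F$ and in $k$ large.

Let $\tilde u,\tilde u'$ correspond to $F,F'$. Testing the difference of the equations with $\tilde u-\tilde u'$ gives
\[
\int_{\M_k}\Big(\frac{\nabla\tilde u}{W}-\frac{\nabla\tilde u'}{W'}\Big)\cdot(\nabla\tilde u-\nabla\tilde u')\le10\|f-f'\|_{L^1}.
\]
The integrand is non-negative, and on each compact set it is at least $c|\nabla\tilde u-\nabla\tilde u'|^2$. By interpolation, the maps
\[
F\mapsto\tau^{-1}\big(\tilde u^k_F-\tilde u^k_F(p)\big)
\]
are equicontinuous from the $C^0$ topology to $C^2$ of each compact set. By the Arzel\`a--Ascoli theorem a subsequence converges, for all $F\in\mathcal F$, to a continuous map $F\mapsto u_F$. Items 1 and 2 pass to the limit.
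\end{proof}

\section{Catenoidal necks}\label{S4}

Let $\Cat\subset\R^n\times\R$ be the catenoid with waist of radius $1$. We write its points as $(y,t)$ with $y=r\theta$, $r\ge1$, $\theta\in\Sp$. Its two halves and its unit normal are
\[
t=\pm c(r),\qquad c(r):=\int_1^r\frac{ds}{\sqrt{s^{2n-2}-1}},\qquad N=\big(-r^{1-n}\theta,\ \pm\sqrt{1-r^{2-2n}}\big).
\]
Set
\[
\Gamma(x):=\int_1^{|x|}s^{1-n}ds,\qquad h(\rho):=\rho\,c(1/\rho),\qquad \mathbb A:=\{x\in\R^n:1/4\le|x|\le1\}.
\]
As $\rho\to0$ we have, smoothly on $\mathbb A$,
\begin{equation}\label{Ecat}
\rho\,c(|x|/\rho)=h(\rho)+\rho^{n-1}\big(\Gamma(x)+o(1)\big),
\end{equation}
and
\begin{equation}\label{Eh}
h(\rho)\sim c(\infty)\rho\ \text{ if }n\ge3,\qquad h(\rho)\sim\rho\log(1/\rho)\ \text{ if }n=2 .
\end{equation}

Let $\Pi_0$, $\Pi_1$ and $\Pi^\perp$ be the projections onto the spherical harmonics of degree $0$, of degree $1$ and of degree at least $2$. We identify the range of $\Pi_1$ with $\R^n$. For a function $\varphi$ on $\Sp$, $H\varphi$ is its harmonic extension to $B_1$. Let $\mathcal B_\Theta$ be the set of $\varphi\in C^{2,\alpha}(\Sp)$ with $\Pi^\perp\varphi=\varphi$ and $\|\varphi\|_{C^{2,\alpha}}\le\Theta$. With the $C^2$ topology it is compact and convex.

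\begin{proposition}[Necks]\label{Pneck}
Let $\Theta\ge1$ and $\eps,\eta\in(0,1)$. For every sufficiently small $\sigma>0$ there is a $C^3$ neighbourhood $\mathcal U$ of the Euclidean metric on $\bar B_1$ with the following property. Let $g\in\mathcal U$ be smooth, let $q\in[\eps,1]$, $|\ell|\le\Theta$ and $\varphi_\pm\in\mathcal B_\Theta$, and set $\rho:=(\sigma q)^{1/(n-1)}$.

Then $(\bar B_1\times[-1,1],g+dt^2)$ contains a compact connected minimal hypersurface whose boundary lies over $\partial B_1$, and whose part over $\mathbb A$ consists of two graphs $t=\pm h(\rho)+\sigma w_\pm$ with
\[
\Pi^\perp(w_\pm|_{\Sp})=\varphi_\pm,\qquad \|w_\pm-(\pm q\Gamma+\ell\cdot x+H\varphi_\pm)\|_{C^{2,\alpha}(\mathbb A)}\le\eta .
\]
Moreover $w_\pm\in C^2(\mathbb A)$ depends continuously on $(g,q,\ell,\varphi_+,\varphi_-)$.
\end{proposition}

Notice that the two ends have the same slope $\ell$, up to a small error. This is the origin of the balancing condition in Section \ref{S5}.

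For $R\ge20$ let $\Cat_R:=\Cat\cap\{r\le R\}$. Let $\|u\|_{k,\delta}$ be the supremum over $z\in\Cat_R$ of $r(z)^{-\delta}$ times the $C^{k,\alpha}$ norm of $u$ on the intrinsic ball of center $z$ and radius $r(z)/4$, computed in the metric multiplied by $r(z)^{-2}$. Let $L=\Delta_\Cat+|\mathrm{II}|^2$ be the Jacobi operator. On the ends it differs from the flat Laplacian by terms of relative size $O(r^{2-2n})$. The next lemma is a variant of the linear theory in \cite{MP,FP}.

\begin{lemma}\label{Llin}
For every $f\in C^{0,\alpha}(\Cat_R)$ there is a unique solution of $Lu=f$ such that $\Pi^\perp u=0$ on $\partial\Cat_R$ and $(\Pi_0+\Pi_1)u$ vanishes, together with its gradient, on the waist. It satisfies $\|u\|_{2,3/2}\le C(n)\|f\|_{0,-1/2}$.
\end{lemma}
\begin{proof}
On harmonics of degree $j$, $L$ acts as an ordinary differential operator $L_j=L_0-j(j+n-2)r^{-2}$. On each end the solutions of $L_ju=0$ behave like $r^j$ and $r^{2-n-j}$, with $\log r$ in place of the latter when $n=2$ and $j=0$. For $j=0,1$ we integrate starting from the waist. The homogeneous solutions are $O(r)$ and $3/2>1$, so the estimate follows by variation of constants.

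Assume now that $f=\Pi^\perp f$. Horizontal translations give $L_1(r^{1-n})=0$, so for $j\ge2$ the function $r^{1-n}$ is a positive strict supersolution of $L_j$. Hence, if $L_ju=0$, then $r^{n-1}|u|$ has no positive interior maximum. This gives uniqueness for the Dirichlet problem in the range of $\Pi^\perp$, and existence by the Fredholm alternative.

By Schauder estimates it remains to bound $\sup r^{-3/2}|u|$. If no uniform bound holds, there are $R_k$ and solutions $u_k$ for which this supremum equals $1$ and is attained at radius $r_k$, while $\|Lu_k\|_{0,-1/2}\to0$. We pass to a subsequence.

If $r_k$ is bounded, the limit is a non-zero Jacobi field $u=\Pi^\perp u$, either on some $\Cat_R$ with zero boundary values, or on $\Cat$ with $u=O(r^{3/2})$. The first case has been excluded. In the second, the component of degree $j\ge2$ must be $O(r^{2-n-j})=o(r^{1-n})$, so it vanishes by the maximum principle above.

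If $r_k\to\infty$, after rescaling by $r_k$ the limit is a non-zero harmonic function bounded by $|x|^{3/2}$, either on $\R^n\setminus\{0\}$ or on a punctured ball with zero boundary values. The singularity at the origin is removable, and no such function exists.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pneck}]
We dilate by $R:=1/\rho$, so that $\sigma=R^{1-n}/q$. Constants depend only on $n,\Theta,\eps$. Suppose first that $g$ is Euclidean.

Fix a smooth rotationally invariant vector field $\xi$ along $\Cat$, with $\xi\cdot N>0$, equal to $\pm\partial_t$ on the two components of $\{r\ge3\}$. The mean curvature of $z\mapsto z+v(z)\xi(z)$ can be written as $L'v+Q(v)$, where $L'v:=L((\xi\cdot N)v)$ and $Q(0)=0$. The catenoid has bounded geometry at scale $r$. Hence, if $s$ is small and $\|v\|_{2,1},\|v'\|_{2,1}\le s$, then
\begin{equation}\label{EQ}
\|Q(v)-Q(v')\|_{0,-1/2}\le Cs\|v-v'\|_{2,3/2}.
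\end{equation}

Let $J$ be the normal component of the rotation field $(-t\ell,\ell\cdot y)$. It is a Jacobi field of degree $1$ in $\theta$, and on the two ends $\pm J/(\xi\cdot N)=\ell\cdot y+o(r)$, together with scaled derivatives. Let $\chi(r)$ be a cutoff equal to $0$ for $r\le3$ and to $1$ for $r\ge4$. On the two halves of $\Cat_R$ define
\[
v_0:=\frac1q\Big(R^{1-n}\frac{J}{\xi\cdot N}\pm\chi(r)R^{2-n}(H\varphi_\pm)(y/R)\Big).
\]
Since $H\varphi_\pm$ vanishes to second order at the origin, the second term is $O(R^{-n}r^2)$, together with scaled derivatives. It is harmonic for $r\geq4$, so $L'v_0=O(R^{-n}r^{2-2n})$. Using \eqref{EQ} and $2n-2\ge n$, we get
\[
\|v_0\|_{2,1}\le CR^{1-n},\qquad \|L'v_0\|_{0,-1/2}\le CR^{-n},\qquad \|Q(v_0)\|_{0,-1/2}\le CR^{2-2n}\le CR^{-n}.
\]

Let $G$ be the right inverse of $L'$ obtained from Lemma \ref{Llin}. On the ball $\|v_1\|_{2,3/2}\le R^{1/2-n}$ we have $\|v_1\|_{2,1}\le CR^{1-n}$. So for $R$ large
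\[
v_1\mapsto-G\big(L'v_0+Q(v_0+v_1)\big)
\]
is a contraction of this ball, with constant $CR^{1-n}$, and its fixed point satisfies $\|v_1\|_{2,3/2}\le CR^{-n}$.

Now fix $\sigma$, so that $R$ ranges in a compact interval. Replacing the Euclidean metric by $g$ changes the mean curvature by a term whose size and Lipschitz constant in $v$ tend to zero as $g$ tends to the Euclidean metric in $C^3$. Hence the same conclusions hold for $g$ in a small neighbourhood $\mathcal U$.

The hypersurface given by $v_0+v_1$ is minimal, and we scale it back by $\rho$. The condition on $\Pi^\perp w_\pm$ holds because $\Pi^\perp v_1=0$ on $\partial\Cat_R$. The contribution of $v_1$ to $w_\pm$ is $O(\sigma^{-1}\rho R^{3/2-n})=O(R^{-1/2})$ in $C^{2,\alpha}(\mathbb A)$. Together with \eqref{Ecat} and the form of $v_0$, this proves the estimate for $\sigma$ small. Finally, $v_1$ is the only solution in the ball that satisfies the linear conditions of Lemma \ref{Llin}. This uniqueness and the $C^{2,\alpha}$ bound give continuous dependence in $C^2$.
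\end{proof}

\section{Proof of Theorem \ref{T3}}\label{S5}

We use the notation of Section \ref{S3} with $B\subset U$ and $\Lambda:=32\sqrt n+2$. We work in $(\M\times\R,g_\tau+dt^2)$, which is homothetic to $(\M\times\R,g+dt^2)$. The small constants are chosen in the following order: first $\eps=\eps(n)$, then $\eta:=\eps^2$, then $\sigma$, and finally $\tau$. The implied constants in $O(\cdot)$ depend only on $n$.

\subsection{A tree of necks}

Consider the finite graph with vertex set $\{0,8,16,24,32\}^n\subset\R^n$, in which two points are adjacent if they differ in exactly one coordinate. Let $\mathcal T$ be its universal covering tree, rooted at a vertex lying over the origin. Let $P_v\in\R^n$ be the point under the vertex $v$. Edges are written $e=(v,v')$, with $v'$ a child of $v$.

For such an edge we have $P_{v'}-P_v=8j\,\ee_i$ with $0<|j|\le4$. We call $i=i(e)$ the direction of $e$, and we set
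\[
m_e:=\frac{P_v+P_{v'}}2,\qquad \chi_e:=\begin{cases}1&\text{if }j\equiv1,2 \pmod 5,\\-1&\text{if }j\equiv3,4\pmod 5.\end{cases}
\]
Let $E_{v,i}$ be the set of edges of direction $i$ from $v$ to its children, and let $k_{v,i}$ be its cardinality. Let $e(v)$ be the edge from the parent of $v$ to $v$, if $v$ is not the root. Write $\delta_{v,i}:=1$ if $e(v)$ exists and has direction $i$, and $\delta_{v,i}:=0$ otherwise. Then $k_{v,i}=4-\delta_{v,i}$. The sign $\chi_e$ is odd in $j$ and has zero sum over the non-zero classes modulo $5$. Hence
\begin{equation}\label{Eflow}
\sum_{e\in E_{v,i}}\chi_e=\delta_{v,i}\,\chi_{e(v)} .
\end{equation}

The hypersurface will be made of \emph{sheets} and \emph{necks}. There are two sheets $S_v^-$ and $S_v^+$ for each vertex $v$. There is one neck for each vertex and one for each edge, and each neck joins a first sheet to a second sheet:
\begin{itemize}
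\item the neck $v$ joins $S_v^-$ to $S_v^+$;
\item the neck $e=(v,v')$ joins $S_v^+$ to $S_{v'}^-$.
\end{itemize}
The graph whose vertices are the sheets and whose edges are the necks is again a tree.

Each neck $\nu$ has a position $x_\nu$ and a signed charge $q_\nu$. They depend on parameters
\begin{equation}\label{Epar}
y_e\in\bar B_{\sqrt\eps}\quad\text{for every edge }e,\qquad z_v=(z_{v,1},\dots,z_{v,n})\in[-\tfrac12,\tfrac12]^n\quad\text{for every vertex }v .
\end{equation}
Let $A(x):=\nabla\Gamma(x)=x/|x|^n$. For $e=(v,v')\in E_{v,i}$ define $\kappa_e$ by $A(m_e-P_v)=\kappa_e\ee_i$, so that $16^{1-n}\le|\kappa_e|\le4^{1-n}$, and write $z_e:=z_{v,i}$. We set
\[
x_v:=P_v,\quad q_v:=1,\qquad\qquad x_e:=m_e+y_e,\quad q_e:=\eps\,\frac{\chi_e+z_e}{\kappa_e}.
\]
For $\eps$ small we have $\eps\le|q_e|\le4^{1-n}$. Moreover each sheet carries at most $4n+1$ necks, their positions are at mutual distance at least $3$, and $\bar B_1(x_\nu)\subset B_\Lambda$.

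Put $q_{\nu,S}:=q_\nu$ if $S$ is the second sheet of $\nu$, and $q_{\nu,S}:=-q_\nu$ if it is the first. The model for the sheet $S$, and its regular part at $\nu$, are
\[
U_S:=\sum_{\nu\text{ on }S}q_{\nu,S}\,\Gamma(\cdot-x_\nu),\qquad U_{S,\nu}:=U_S-q_{\nu,S}\,\Gamma(\cdot-x_\nu).
\]
If $\nu$ has first sheet $S_1$ and second sheet $S_2$, the difference of slopes at $\nu$ is
\[
D_\nu:=\nabla U_{S_2,\nu}(x_\nu)-\nabla U_{S_1,\nu}(x_\nu).
\]

\begin{lemma}[Balancing terms]\label{Lbal}
For an edge $e=(v,v')$ let $M_e:=2\,DA(m_e-P_v)$. Then $M_e$ is invertible, $M_e^{-1}=O(1)$, and
\[
D_e=-M_ey_e+O(\eps),\qquad D_v\cdot\ee_i=\eps\big(k_{v,i}\,z_{v,i}-\delta_{v,i}\,z_{e(v)}\big)+O(\eps^{3/2}).
\]
\end{lemma}
\begin{proof}
The matrix $DA(x)$ has eigenvalues $|x|^{-n}$ and $(1-n)|x|^{-n}$, which gives the claim on $M_e$. From the definitions,
\[
D_e=-A(x_e-P_{v'})-A(x_e-P_v)+\sum_{e'}q_{e'}A(x_e-x_{e'}),
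\]
where $e'$ runs over the other edges from $v$ to its children. The sum is $O(\eps)$. Since $A$ is odd and $m_e-P_{v'}=-(m_e-P_v)$, the first two terms equal $-M_ey_e+O(|y_e|^2)$.

Similarly $D_v=\sum_eq_eA(x_e-P_v)$, where $e$ runs over all the edges containing $v$. Replacing $x_e$ by $m_e$ gives an error $O(\eps^{3/2})$. After this replacement, an edge $e\in E_{v,i}$ contributes $\eps(\chi_e+z_{v,i})\ee_i$, and the edge $e=e(v)$ contributes $-\eps(\chi_e+z_e)\ee_{i(e)}$. We conclude by \eqref{Eflow}.
\end{proof}

\subsection{The fixed point argument}

The functions $U_{S,\nu}$ are harmonic on $B_2(x_\nu)$ and bounded there in terms of $n$. So we can fix $\Theta=\Theta(n)$ such that, for all choices of the parameters \eqref{Epar},
\begin{equation}\label{ETheta}
|\nabla U_{S,\nu}(x_\nu)|+\|\Pi^\perp U_{S,\nu}\|_{C^{2,\alpha}}\le\Theta-1 .
\end{equation}
Here and below, in formulas concerning the neck $\nu$, we translate $x_\nu$ to the origin, and the projections act on traces on $\partial B_1(x_\nu)$.

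Let $\mathcal P$ be the set of all families $(y_e,z_v,\ell_\nu,\varphi_{\nu,S})$, where $y_e,z_v$ are as in \eqref{Epar}, $\ell_\nu\in\bar B_\Theta$ for each neck $\nu$, and $\varphi_{\nu,S}\in\mathcal B_\Theta$ for each of the two sheets $S$ of $\nu$. With the product topology, $\mathcal P$ is a compact convex subset of a locally convex space. We attach necks and sheets to each point of $\mathcal P$.

\medskip
\emph{The necks.} For $\sigma$ small and then $\tau$ small, Proposition \ref{Pneck} applies on every ball $\bar B_1(x_\nu)$ with the metric $g_\tau$, with $q=|q_\nu|$ and $\ell=\ell_\nu$. We assign to the sheet $S$ the upper end if $q_{\nu,S}>0$ and the lower end otherwise, and we prescribe $\varphi_{\nu,S}$ on that end. We obtain a neck $\mathcal N_\nu$ of size $\rho_\nu:=(\sigma|q_\nu|)^{1/(n-1)}$, whose ends are described by functions
\begin{equation}\label{Ew}
w_{\nu,S}=q_{\nu,S}\Gamma+\ell_\nu\cdot x+H\varphi_{\nu,S}+O(\eta)\quad\text{in }C^{2,\alpha}(\mathbb A),\qquad \Pi^\perp w_{\nu,S}=\varphi_{\nu,S}.
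\end{equation}

\emph{The sheets.} Let $\zeta$ be a smooth radial function, equal to $0$ on $B_{1/3}$ and to $1$ outside $B_{1/2}$. Define
\[
F_S:=\sigma^{-1}\Ms_\tau(\sigma\zeta w_{\nu,S})\quad\text{on }B_1(x_\nu),\ \text{ for every neck }\nu\text{ on }S,
\]
and $F_S:=0$ elsewhere. Since the necks are minimal, $F_S$ is supported in the annuli $\{1/3\le|x-x_\nu|\le1/2\}$. By \eqref{Ew} and interior estimates for the minimal surface equation, $\|F_S\|_{C^2}\le C_0(n)$. For $\sigma,\tau$ small, Proposition \ref{Psheet} gives functions $u_S:=u_{F_S}$ on $\M$.

\begin{lemma}\label{Lmodel}
If $\sigma,\tau\le\eta$, there are constants $c_S$ such that $\sigma^{-1}u_S=U_S+c_S+O(\eta)$ in $C^{2,\alpha}(\partial B_1(x_\nu))$, for every neck $\nu$ on $S$.
\end{lemma}
\begin{proof}
Let $h_\nu:=\ell_\nu\cdot x+H\varphi_{\nu,S}$, which is harmonic on $B_1(x_\nu)$. The function
\[
Z_\nu:=q_{\nu,S}\,\zeta\Gamma-(1-\zeta)h_\nu
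\]
is smooth on $\R^n$ and equals $q_{\nu,S}\Gamma$ outside $B_{1/2}(x_\nu)$. On $B_1(x_\nu)$ its Laplacian equals that of $\zeta(q_{\nu,S}\Gamma+h_\nu)$. By \eqref{Ew}, the difference $F_S-\sum_\nu\Delta Z_\nu$ is $O(\eta)$ in $C^0$, and it is supported in the balls $\bar B_{1/2}(x_\nu)$. Since $\nabla Z_\nu\to0$ at infinity, $P(\Delta Z_\nu)-Z_\nu$ is constant. Therefore, up to a constant, $PF_S=U_S+O(\eta)$ in $C^{2,\alpha}$ on the spheres $\partial B_1(x_\nu)$. We conclude by item 2 of Proposition \ref{Psheet}.
\end{proof}

\begin{proposition}[Key step: matching]\label{Pmatch}
There is a point of $\mathcal P$ such that $u_S-\sigma w_{\nu,S}$ is constant on $\partial B_1(x_\nu)$, for every sheet $S$ and every neck $\nu$ on $S$.
\end{proposition}
\begin{proof}
Let $b_{\nu,S}:=\Pi_1(\sigma^{-1}u_S-w_{\nu,S})\in\R^n$. The degree one part of the trace of a harmonic function is its gradient at the center. So Lemma \ref{Lmodel} and \eqref{Ew} give
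\[
b_{\nu,S}=\nabla U_{S,\nu}(x_\nu)-\ell_\nu+O(\eta).
\]
If $S_1,S_2$ are the first and second sheets of $\nu$, set $\mathcal D_\nu:=b_{\nu,S_2}-b_{\nu,S_1}$. Then $\mathcal D_\nu=D_\nu+O(\eps^2)$. Define a map on $\mathcal P$ by
\[
\varphi'_{\nu,S}:=\Pi^\perp(\sigma^{-1}u_S),\qquad \ell'_\nu:=\ell_\nu+b_{\nu,S_1},\qquad y'_e:=y_e+M_e^{-1}\mathcal D_e,\qquad z'_{v,i}:=z_{v,i}-\frac{\mathcal D_v\cdot\ee_i}{\eps\,k_{v,i}} .
\]
By \eqref{ETheta}, the norms of $\varphi'_{\nu,S}$ and $\ell'_\nu$ are at most $\Theta-1+O(\eta)$. By Lemma \ref{Lbal},
\[
|y'_e|=O(\eps),\qquad |z'_{v,i}|\le\frac{\delta_{v,i}\,|z_{e(v)}|}{k_{v,i}}+O(\sqrt\eps)\le\frac16+O(\sqrt\eps).
\]
The last inequality is where the branching of the tree is used. Hence, if $\eps=\eps(n)$ is small, the map sends $\mathcal P$ into itself.

Each coordinate of the image depends on finitely many coordinates of $\mathcal P$, and it does so continuously by Propositions \ref{Psheet} and \ref{Pneck}. The Schauder--Tychonoff theorem gives a fixed point. At this point $\Pi^\perp(\sigma^{-1}u_S-w_{\nu,S})=0$, $b_{\nu,S_1}=0$ and $\mathcal D_\nu=0$, so that also $b_{\nu,S_2}=0$. This is the claim.
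\end{proof}

\subsection{Conclusion}

Take the point given by Proposition \ref{Pmatch}. On $B_1(x_\nu)$ the functions $u_S$ and $\sigma\zeta w_{\nu,S}$ solve the same equation $\Ms_\tau u=\sigma F_S$, and their boundary values differ by a constant. By uniqueness for the Dirichlet problem they differ by that constant on the whole ball. Thus, over the annulus $\{1/2<|x-x_\nu|<1\}$, the graph of $u_S$ is a vertical translate of the corresponding end of $\mathcal N_\nu$.

For each sheet $S$ consider the graph of $u_S$ over $\M\setminus\bigcup_{\nu\text{ on }S}\bar B_{1/2}(x_\nu)$. It is connected, and it is minimal because $F_S$ vanishes there. Sheets and necks form a tree. So, starting from the root, we can translate all of them vertically in such a way that each neck coincides with its two sheets over its annulus. Identifying these annuli, we obtain a smooth, connected, immersed minimal hypersurface $\Sigma$ without boundary.

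It remains to control the heights. Let $t_v$ be the translation applied to the neck $\mathcal N_v$, with $t_v=0$ at the root, and let $\rho:=\sigma^{1/(n-1)}$. We have $w_{\nu,S}=O(1)$ and $\osc_{B_\Lambda}u_S=O(\sigma)$. For an edge $e=(v,v')$, follow the upper half of $\mathcal N_v$, the sheet $S_v^+$, the neck $\mathcal N_e$, the sheet $S_{v'}^-$ and the lower half of $\mathcal N_{v'}$. This gives
\[
t_{v'}-t_v=2h(\rho)+2\operatorname{sign}(q_e)\,h(\rho_e)+O(\sigma).
\]
The ratio $\rho_e/\rho$ lies in $[\eps^{1/(n-1)},1/4]$. By \eqref{Eh}, for $\sigma$ small we have $h(\rho_e)\le h(\rho)/3$, and $\sigma/h(\rho)\to0$ as $\sigma\to0$. Therefore $t_{v'}\ge t_v+h(\rho)$, and
\[
t_v\ge k\,h(\rho)\qquad\text{for every vertex }v\text{ of generation }k .
\]

By item 1 of Proposition \ref{Psheet}, the neck $v$, the sheets $S_v^\pm$ and the necks from $v$ to its children lie at heights within $10/\tau+O(1)$ of $t_v$. Hence the height is bounded from below on $\Sigma$ and is not bounded from above. Every generation is finite, so only finitely many sheets and necks meet each set $\M\times(-\infty,T]$. The necks are compact, and the closure of each sheet is a graph over a closed subset of $\M$. So the immersion is proper.

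All the necks lie over $B_\Lambda\subset U$. Scaling back and translating upwards, we obtain Theorem \ref{T3}. \qed

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S6}

The next proposition is Ding's theorem \cite{Ding}. We include a proof based on the lemmas of Section \ref{S2}.

\begin{proposition}\label{Psuff}
A complete area-parabolic manifold has the Half Space Property.
\end{proposition}
\begin{proof}
Let $\Sigma$ be a connected, properly immersed minimal hypersurface with height bounded from below. After a translation, $\inf_\Sigma t=0$. If the infimum is attained, as happens when $\M$ is compact, $\Sigma$ is a slice by the maximum principle. Suppose that it is not attained. By properness there are a closed ball $K$ and $\delta\in(0,1)$ such that $\Sigma$ does not meet $K\times[0,\delta]$. Let $\vartheta\ge0$ be a smooth non-zero function supported in $K$.

Choose $\psi_k\in\Lip_c(\M)$ with $0\le\psi_k\le1$ and $\int\Phi(|\nabla\psi_k|)\le1/k$, equal to $1$ on compact sets that contain $K$ and exhaust $\M$. Let $\Omega_k\supset\supp\,\psi_k$ be a smooth bounded domain, and let $\M_k$ be a closed manifold containing a neighbourhood of $\bar\Omega_k$. Let $V_k>0$ be smooth on $\M_k$. We take it equal on $\supp\,\psi_k$ to a constant at most $1/k$, so small that $\int V_k\psi_k^2\le1/k$. Near $\partial\Omega_k$ we take it large enough for Lemma \ref{Lcollar} with $\kappa=1/k$.

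For $s\in[0,1]$, the solutions of $\Ms u=(V_k+\vartheta)u-s\delta\vartheta$ take values in $[0,\delta]$ by the maximum principle. So Lemma \ref{Lcont} gives a solution $u_k$ for $s=1$, and $u_k\le1/k$ on $\partial\Omega_k$. This solution minimizes the convex functional
\[
\int_{\M_k}\Phi(|\nabla u|)+\tfrac12V_ku^2+\tfrac12\vartheta(u-\delta)^2 .
\]
Comparing with $\delta\psi_k$, the minimum is at most $2/k$. By Proposition \ref{Pgrad}, it follows that $u_k\to\delta$ locally uniformly on $\M$.

We claim that $u_k(x)-t\le1/k$ for all $(x,t)\in\Sigma$ with $x\in\bar\Omega_k$. Otherwise, by properness, $u_k(x)-t$ attains on this set a maximum larger than $1/k$. At a maximum point $x\notin\partial\Omega_k$ because $t>0$, and $x\notin K$ because $u_k\le\delta$. So $\Sigma$ touches from above a translate of the graph of $u_k$, at a point where $\Ms u_k=V_ku_k>0$. This contradicts the minimality of $\Sigma$. Letting $k\to\infty$ we get $t\ge\delta$ on $\Sigma$, against $\inf_\Sigma t=0$.
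\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Theorem \ref{T2} is the combination of Theorem \ref{T3} and Proposition \ref{Psuff}. Theorem \ref{T1} follows from it and Proposition \ref{PRic}.
\end{proof}

\section{Applications}\label{S7}

\begin{proof}[Proof of Corollary \ref{C1}]
Area-parabolicity can be tested on large compact sets. By the last inequality in \eqref{EW}, it is preserved by bi-Lipschitz equivalences outside compact sets. So item 1 follows from Theorem \ref{T2}.

In items 2 and 3 the Ricci curvature is bounded from below, and Theorem \ref{T1} applies. In both cases the stated condition is equivalent to parabolicity by theorems of Varopoulos, see \cite{Gri} for item 2 and \cite{VSC} for item 3.
\end{proof}

For rotationally symmetric manifolds the criterion is explicit, and it shows that the curvature bound in Theorem \ref{T1} cannot be removed.

\begin{example}\label{Ex}
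Let $\M$ be $\R^n$ with a complete smooth metric $dr^2+\phi(r)^2d\theta^2$, and let $a(r)$ be the area of the sphere of radius $r$. Then $\M$ has the Half Space Property if and only if
\[
\int_1^{+\infty}\frac{dr}{a(r)}=+\infty\qquad\text{or}\qquad\liminf_{r\to+\infty}a(r)=0 .
\]
The first condition is parabolicity. If the second holds, $\Phi(s)\le s$ and steep radial cutoffs show that $\M$ is area-parabolic.

Suppose that both fail, and let $0<\lambda\le\inf_{r\ge1}a(r)$. We have $\Phi(s)\ge sx-x^2$ for $x\in[0,1]$. Taking $x=\lambda/a(r)$, for every $\psi\in\Lip_c(\M)$ equal to $1$ on $\{r\le1\}$ we obtain
\[
\int_\M\Phi(|\nabla\psi|)\ge\lambda-\lambda^2\int_1^{+\infty}\frac{dr}{a(r)},
\]
which is positive for $\lambda$ small. So $\M$ is not area-parabolic, and the Half Space Property fails by Theorem \ref{T2}.
\end{example}

\end{document}
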